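\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Alt}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Half-solvable links and the free metabelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
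A knot is $0.5$-solvable, in the sense of Cochran, Orr, and Teichner, exactly when it is algebraically slice. We find the corresponding criterion for links. First, we prove that an $m$-component link is $0.5$-solvable if and only if its Alexander nullity is $m-1$ and two further invariants vanish. One is a Witt class which generalizes the algebraic concordance class of a knot. The other lies in $(\Z/2)^{\binom m5}$, so it appears only for links with at least five components. Second, we show that both invariants take all possible values. As a consequence, we obtain a complete set of invariants for string links modulo $0.5$-solvable ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A link $L\subset S^3$ with vanishing linking numbers is \emph{$0.5$-solvable} if its zero surgery bounds a spin $4$-manifold with the same first homology, half of whose second homology is carried by disjoint framed surfaces that lift to the universal abelian cover; see Definition \ref{def:solvable}. This is the first level of the solvable filtration of Cochran, Orr, and Teichner \cite{COT} (see \cite{Harvey} for links) at which a covering space is involved. For knots, the bottom of the filtration has a classical description: a knot is $0$-solvable if and only if its Arf invariant vanishes, and $0.5$-solvable if and only if it is algebraically slice \cite{COT}.

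Martin extended the first of these statements to links, proving that $0$-solvability is decided by Arf invariants, triple linking numbers, and the parity of Sato-Levine invariants \cite{Martin}. For the second, as far as we know, only necessary conditions have been found. Martin showed that Sato-Levine invariants obstruct $0.5$-solvability, and Conway, Nagel, and Toffoli showed that multivariable signatures and nullities are preserved by the closely related notion of $0.5$-solvable cobordism \cite{CNT}. Higher levels are obstructed by Milnor invariants \cite{Otto} and by the Blanchfield form \cite{Kim}. Here we give a condition which is both necessary and sufficient.

\subsection{Three obstructions}
Let $L$ have $m$ components. The first obstruction is the \emph{Alexander nullity} $\beta(L)$, the rank of the first homology of the universal abelian cover of the exterior as a module over $\Z[\Z^m]$. For the unlink it is $m-1$.

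When $\beta(L)=m-1$, the group of the zero surgery maps to a localization of the free metabelian group. From the image of the fundamental class we extract the \emph{metabelian invariant}
\[
\kappa(L)\in H_5(\Z^m;\Z/2)\cong(\Z/2)^{\binom m5};
\]
see Definition \ref{def:kappa}. When $\kappa(L)=0$, we define the \emph{Witt invariant} $w(L)$; see Definition \ref{def:w}. It lies in the reduced Witt group $\W_m$ of Hermitian forms over the ring of rational functions $f/g$ with $f,g\in\Z[t_1^{\pm1},\dots,t_m^{\pm1}]$ and $g(1,\dots,1)=1$.

\begin{theorem}\label{thm:main}
An $m$-component link $L$ is $0.5$-solvable if and only if $\beta(L)=m-1$, $\kappa(L)=0$, and $w(L)=0$.
\end{theorem}

For $m\le4$ the second condition is empty, and the nullity and the Witt invariant suffice. One might expect the same for all $m$, but the next theorem shows that $\kappa$ cannot be dropped.

\begin{theorem}\label{thm:realization}
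Let $m\geq 1$.
\begin{enumerate}
\item Every element of $H_5(\Z^m;\Z/2)$ is $\kappa(L)$ for a link $L\subset S^3$ with $\beta(L)=m-1$.
\item Every element of $\W_m$ is $w(L)$ for a link $L\subset S^3$ with $\beta(L)=m-1$ and $\kappa(L)=0$.
\end{enumerate}
\end{theorem}

These invariants are additive for string links. Let $\mathcal C(m)$ be the concordance group of $m$-strand string links, let $\F_{0.5}$ be the normal subgroup of those with $0.5$-solvable closure, and let $\gamma$ be the Gassner representation of $\mathcal C(m)$ \cite{LeDimet,KLW}.

\begin{corollary}\label{cor:string}
We have $\F_{0.5}\subset\ker\gamma$, and there is an exact sequence
\[
0\to\W_m\to\ker\gamma/\F_{0.5}\xrightarrow{\ \kappa\ }(\Z/2)^{\binom m5}\to0 .
\]
\end{corollary}

Thus two string links $\sigma$ and $\tau$ agree in $\mathcal C(m)/\F_{0.5}$ exactly when they have the same Gassner matrix and both $\kappa$ and $w$ vanish on the closure of $\sigma\tau^{-1}$. For braids this gives a $4$-dimensional reformulation of a classical question.

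\begin{corollary}\label{cor:braid}
The Gassner representation of the pure braid group $P_m$ is faithful if and only if no non-trivial element of $P_m$ has $0.5$-solvable closure.
\end{corollary}

\begin{remark}
The pattern of a homological obstruction followed by a Witt class is familiar from the homology surgery of Cappell and Shaneson \cite{CS}. The invariant $\kappa$ is a metabelian quotient of the kind of invariant which Levine defined using the algebraic closure of the free group \cite{Levine89}. Its target comes from the $2$-torsion in the homology of free metabelian groups, found in degree two by Gupta \cite{Gupta} and studied in all degrees by Kuz'min \cite{Kuzmin}. The proof that $w$ is well-defined uses Ranicki's algebraic theory of surgery \cite{Ranicki80,Ranicki92}.
\end{remark}

\subsection{Open questions}
Corollary \ref{cor:string} reduces the study of $\mathcal C(m)/\F_{0.5}$ to that of two groups of matrices, whose structure we do not determine.

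\begin{question}
Is an element of $\W_m$ determined by its Witt class over $\Q(t_1,\dots,t_m)$? Which matrices lie in the image of $\gamma$?
\end{question}

Our links with $\kappa\ne0$ come from a bordism argument, which does not produce a small diagram.

\begin{question}
Can $\kappa$ be written in terms of Milnor invariants? What is the simplest five-component link with $\kappa\neq0$?
\end{question}

\subsection*{Organization}
Section \ref{sec:background} fixes notation and recalls the definition of $0.5$-solvability. In Section \ref{sec:kappa} we construct $\kappa$. In Section \ref{sec:w} we construct $w$ and prove Theorem \ref{thm:main}, assuming that $w$ is well-defined (Theorem \ref{thm:invariance}). Section \ref{sec:realization} contains the proofs of Theorem \ref{thm:realization} and of the two corollaries. Theorem \ref{thm:invariance} is proved in Section \ref{sec:invariance}.

\section{Background on solvable links}\label{sec:background}
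All manifolds are smooth, compact, and oriented, and all links are ordered and oriented. Homology has integer coefficients unless others are shown.

Let $H\cong\Z^m$ be the multiplicative free abelian group on $t_1,\dots,t_m$. Let $\Lambda=\Z[H]$, with augmentation $\eps\colon\Lambda\to\Z$ and involution $\overline{t_i}=t_i^{-1}$. We set
\[
S=\eps^{-1}(1),\qquad R=S^{-1}\Lambda,\qquad I=\ker(\eps\colon R\to\Z).
\]
The ring $R$ is a Noetherian domain which is flat over $\Lambda$, and $I$ lies in its Jacobson radical. A square matrix over $R$ is invertible if and only if its augmentation is invertible over $\Z$. In particular, vectors in $R^n$ are part of a basis if their augmentations are part of a basis of $\Z^n$.

\begin{definition}
Two invertible Hermitian matrices over $R$ are \emph{equivalent} if they become congruent after adding diagonal blocks $\langle\pm1\rangle$ to each. We write $\W_m$ for the set of equivalence classes, with the operation of block sum.
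\end{definition}

Since $H$ has no element of order two, an element of $\Lambda$ which is fixed by the involution and has even augmentation is of the form $u+\bar u$. Using denominators $s\bar s$, the same holds in $R$. Hence every Hermitian matrix $B$ over $R$ can be written as
\begin{equation}\label{eqn:even}
B=\eps(B)+T+T^*.
\end{equation}
It follows that a metabolic matrix $\left(\begin{smallmatrix}0&1\\1&C\end{smallmatrix}\right)$ is congruent to an integer matrix. Odd indefinite unimodular integer forms are diagonal, so metabolic matrices are trivial in $\W_m$. Therefore $\W_m$ is a group in which $-B$ is inverse to $B$. Moreover, $B$ is trivial if and only if it becomes metabolic after adding blocks $\langle\pm1\rangle$.

\subsection{Fillings and reductions}
Let $L$ be an $m$-component link with vanishing linking numbers, and let $M_L$ be its zero surgery. The meridians identify $H_1(M_L)$ with $H$. A \emph{filling} of $M_L$ is a connected $4$-manifold $V$ with $\partial V=M_L$ such that $H_1(M_L)\to H_1(V)$ is an isomorphism. By duality, the map $H_2(M_L)\to H_2(V)$ is then zero, and $H_2(V)$ is free with unimodular intersection form. We write $\lambda$ for the intersection form on $H_2(V;R)$, and $\eps\colon H_2(V;R)\to H_2(V)$ for the change of coefficients. Unlike the case of knots, this map need not be onto.

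\begin{definition}\label{def:reduction}
Let $V$ be a filling, or a closed connected $4$-manifold with $H_1(V)=H$. A \emph{reduction} of $V$ is a list $q_1,\dots,q_k,p_1,\dots,p_l\in H_2(V;R)$ with $2k+l=b_2(V)$ such that
\begin{enumerate}
\item the classes $\eps(q_i)$ and $\eps(p_j)$ together are part of a basis of $H_2(V)$, and
\item $\lambda(q_i,q_j)=0$ and $\lambda(q_i,p_j)=0$ for all $i$ and $j$.
\end{enumerate}
The \emph{form} of the reduction is the $l\times l$ matrix $B=(\lambda(p_i,p_j))$.
\end{definition}

The classes in (1) are a basis for the orthogonal complement of the isotropic summand spanned by the $\eps(q_i)$. Hence $\eps(B)$ is unimodular, and $B$ is invertible over $R$.

\begin{definition}[\cite{COT,Harvey}]\label{def:solvable}
A link $L$ is \emph{$0.5$-solvable} if its linking numbers vanish and $M_L$ has a spin filling which admits a reduction with $l=0$.
\end{definition}

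The original definition uses classes in $H_2(V;\Lambda)$ with vanishing self-intersection numbers, and a common variant uses embedded surfaces. The proof of the next lemma, a standard tubing argument, shows that these versions agree with ours.

\begin{lemma}\label{lem:surfaces}
Let $\{q_i,p_j\}$ be a reduction of a filling $V$. After multiplication by elements of $S$, the $q_i$ are represented by lifts of disjoint connected embedded surfaces $F_i$ with trivial normal bundles, for which $H_1(F_i)\to H$ is zero. Let $V_0$ be their exterior and let $N=\bigsqcup F_i\times S^1\subset\partial V_0$. Then
\begin{enumerate}
\item $H_1(V_0)=H$, and $H_1(N)\to H$ is zero,
\item $H_2(V_0;R)\to H_2(V_0)$ is onto, and
\item if $l=0$, then $H_2(N)\to H_2(V_0)$ is onto.
\end{enumerate}
\end{lemma}
\begin{proof}
Clear denominators, and represent the $q_i$ by connected immersed surfaces which lift to the $H$-cover. Since $\eps(q_i)^2=0$, we can add cusps to make the normal bundles trivial. The self-intersection numbers then satisfy $\mu+\bar\mu=\lambda(q_i,q_i)=0$, and so they vanish because $H$ has no element of order two. Thus all double points come in pairs with opposite signs and the same element of $H$. We remove each pair by tubing one sheet along an arc in the other. The tubes lift to the cover and do not change the homology classes there.

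Now consider the exact sequence
\[
H_3(V,V_0)\to H_2(V_0)\to H_2(V)\to\Z^k\to H_1(V_0)\to H_1(V)\to0 .
\]
The third map records intersections with the $F_i$. It is onto, which gives (1). Its kernel is spanned by the $\eps(q_i)$ and $\eps(p_j)$. The image of the first map comes from $H_2(N)$, as do push-offs of the $F_i$, which gives (3). By the same sequence with $R$ coefficients, each $p_j$ comes from $H_2(V_0;R)$. Since $N$ lifts to the cover, (2) follows.
\end{proof}

\section{The metabelian invariant}\label{sec:kappa}
Define $\partial\colon R^m\to R$ by $\partial e_i=t_i-1$, and let $A=\ker\partial$. By exactness of the Koszul complex, the vectors $(t_i-1)e_j-(t_j-1)e_i$ generate $A_\Lambda=A\cap\Lambda^m$ over $\Lambda$, and so they generate $A$ over $R$. In particular $A\subset IR^m$. Let
\[
G=\{(a,h)\in R^m\rtimes H\mid\partial a=h-1\}.
\]
This is the extension of $H$ by $A$ whose class in $H^2(H;A)$ is that of the exact sequence
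\begin{equation}\label{eqn:yoneda}
0\to A\to R^m\to R\to\Z\to0.
\end{equation}
Any $R$-linear map $\alpha\colon R^m\to R^m$ with $\partial\alpha=\partial$ is the identity modulo $I$. It is therefore invertible, and induces an automorphism of $G$ which we call \emph{linear}.

For $s\in S$, let $G_s\subset G$ be generated by $s^{-1}A_\Lambda$ and the elements $x_i=(e_i,t_i)$. These groups are finitely generated, and $G$ is their directed union. The group $G_1$ is the free metabelian group in its Magnus embedding. The commutator subgroup of $G_s$ contains $A_\Lambda$, which is generated by the $[x_i,x_j]$, and it contains $(1-s)s^{-1}A_\Lambda$. Hence it contains $s^{-1}A_\Lambda$, and
\begin{equation}\label{eqn:Gs}
H_1(G_s)=H.
\end{equation}

\begin{definition}
Let $X$ be a connected finite complex with $H_1(X)=H$. A \emph{metabelian lift} for $X$ is a homomorphism $\rho\colon\pi_1(X)\to G$ whose projection to $H$ is the abelianization.
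\end{definition}

The following lemma is a form of the known relationship between Alexander nullity and metabelian quotients; compare \cite{Hillman}.

\begin{lemma}\label{lem:lift}
For such a complex $X$, the following are equivalent.
\begin{enumerate}
\item $H_1(X;R)$ has rank $m-1$.
\item $H_2(X;R)\to H_2(X)$ is onto.
\item $X$ has a metabelian lift.
\end{enumerate}
Any two metabelian lifts differ by a linear automorphism of $G$.
\end{lemma}
\begin{proof}
Let $\A(X)=H_1(X,*;R)$, and define $p\colon R^m\to\A(X)$ by sending $e_i$ to the class of a loop representing $t_i$. Since $\A(X)/I\A(X)=H_1(X)$, Nakayama's lemma shows that $p$ is onto, and $\ker p\subset IR^m$. We show that each condition is equivalent to $\ker p=0$.

For (1), note that the rank of $\A(X)$ is one more than the rank of $H_1(X;R)$. For (2), the universal coefficient spectral sequence identifies the cokernel of $H_2(X;R)\to H_2(X)$ with $\operatorname{Tor}^R_1(\A(X),\Z)=\ker p/I\ker p$, and we apply Nakayama's lemma again.

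For (3), the first coordinate of a metabelian lift is a crossed homomorphism. Thus lifts correspond to $R$-linear maps $f\colon\A(X)\to R^m$ for which $\partial f$ is the boundary map $\A(X)\to R$. If $p$ is an isomorphism we may take $f=p^{-1}$. Conversely, any such $f$ has $\partial fp=\partial$. Then $fp$ is invertible, so both $p$ and $f$ are isomorphisms. This also proves the last statement.
\end{proof}

\begin{lemma}\label{lem:link}
A link $L$ has $\beta(L)=m-1$ if and only if its linking numbers vanish and $M_L$ has a metabelian lift.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:lift}, it suffices to show that a metabelian lift for the exterior kills the longitudes. Let $(a,t_i)$ and $(c,h)$ be the images of the $i$th meridian and longitude. They commute, so $(t_i-1)c=(h-1)a$. Since $a-e_i\in A$, the $i$th coordinate of $a$ is a unit, and $t_i-1$ divides $h-1$. But $h=\prod_{j\ne i}t_j^{lk(L_i,L_j)}$, so $h=1$, and then $c=0$.
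\end{proof}

Next we compute the group in which $\kappa$ takes values. For $G_1$, calculations of this kind are due to Kuz'min \cite{Kuzmin}; we include a proof which covers both groups.

\begin{proposition}\label{prop:H3}
There is an isomorphism
\[
H_3(G)/\im H_3(A)\cong H_5(H;\Z/2)
\]
which is invariant under linear automorphisms. Moreover, $H_3(G_1)$ maps onto this quotient.
\end{proposition}
\begin{proof}
We use the following observation three times: if $0\to X\to P_1\to P_0\to Y\to0$ is an exact sequence of $\Lambda$-modules with $P_0$ and $P_1$ flat, then $H_{p+2}(H;Y)\cong H_p(H;X)$ for $p\ge1$. In this proof tensor, exterior, and symmetric powers are over $\Z$, with $H$ acting diagonally.

Consider the spectral sequence $E^2_{p,q}=H_p(H;\Alt^qA)\Rightarrow H_{p+q}(G)$. The differential $d^2\colon E^2_{p+2,0}\to E^2_{p,1}$ is the cap product with the extension class, so by \eqref{eqn:yoneda} it is an isomorphism for $p\ge1$. Hence $E^3_{3,0}$, $E^3_{4,0}$, and $E^3_{2,1}$ vanish, and $d^2$ is zero on $E^2_{3,1}$. It follows that
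\[
H_3(G)/\im H_3(A)=E^\infty_{1,2}=H_1(H;\Alt^2A).
\]
We now use the exact sequences
\begin{gather*}
0\to\Alt^2A\to\Alt^2(R^m)\to R^m\otimes I\to\Sym^2I\to0,\\
0\to\Sym^2I\to\Sym^2R\to R\to\Z/2\to0.
\end{gather*}
The first is the Koszul sequence associated with the extension $0\to A\to R^m\to I\to0$ of torsion-free abelian groups; its middle map is $x\wedge y\mapsto x\otimes\partial y-y\otimes\partial x$. In the second, the middle map is $xy\mapsto\eps(x)y+\eps(y)x$, and exactness follows from $R=\Z\oplus I$.

All four middle terms are flat over $\Lambda$. Indeed, $R$ is a direct limit of copies of $\Lambda$. The exterior and symmetric squares of a free $\Lambda$-module are free because $H$ has no element of order two, and $\Lambda\otimes I$ is induced from a torsion-free abelian group. Therefore
\[
H_1(H;\Alt^2A)\cong H_3(H;\Sym^2I)\cong H_5(H;\Z/2).
\]
A linear automorphism acts on the first sequence and is the identity on $\Sym^2I$, which proves invariance. The whole argument also applies to $G_1$, with $\Lambda$ in place of $R$, and it is natural for the inclusion $G_1\subset G$. This proves the last statement.
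\end{proof}

\begin{definition}\label{def:kappa}
Let $\beta(L)=m-1$, and let $\rho$ be a metabelian lift for $M_L$. The \emph{metabelian invariant} $\kappa(L)\in H_5(H;\Z/2)$ is the class of $\rho_*[M_L]$ in $H_3(G)/\im H_3(A)$.
\end{definition}

By Lemma \ref{lem:lift} and Proposition \ref{prop:H3}, this does not depend on $\rho$.

\section{The Witt invariant}\label{sec:w}
We begin by showing that the first two obstructions measure exactly whether a reduction exists.

\begin{proposition}\label{prop:existence}
Let $L$ have vanishing linking numbers. Then $M_L$ has a filling which admits a reduction if and only if $\beta(L)=m-1$ and $\kappa(L)=0$.
\end{proposition}
\begin{proof}
Given a reduction, let $V_0$ and $N$ be as in Lemma \ref{lem:surfaces}. By Lemma \ref{lem:lift}, $V_0$ has a metabelian lift $\rho$. This restricts to a metabelian lift for $M_L$, so $\beta(L)=m-1$. The group of each component of $N$ maps into $A$, and $V_0$ is a bordism over $G$ from $M_L$ to $N$. Hence $\kappa(L)=0$.

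Conversely, suppose that $\rho$ is a metabelian lift for $M_L$ with $\rho_*[M_L]\in\im H_3(A)$. The group $H_3(A)=\Alt^3A$ is generated by maps of $3$-tori, and oriented bordism agrees with homology in dimension three. So there is a connected bordism $V_0$ over $G$ from $M_L$ to a union of $k$ copies of $T^3$ whose groups map into $A$.

The image of $\pi_1(V_0)$ lies in some $G_s$, and after taking connected sums with $S^1\times S^3$ we may assume that it equals $G_s$. By \eqref{eqn:Gs}, the kernel of $H_1(V_0)\to H$ is then generated by finitely many loops which are trivial in $G$. After surgery on these loops, $H_1(V_0)=H$ and $V_0$ has a metabelian lift. By Lemma \ref{lem:lift}, the map $H_2(V_0;R)\to H_2(V_0)$ is onto.

Fill each $T^3$ with $T^2\times D^2$. Since $H_1(T^3)\to H$ is zero, the result $V$ is a filling of $M_L$, and the core tori lift to classes $q_1,\dots,q_k\in H_2(V;R)$ with $\lambda(q_i,q_j)=0$. For the same reason the sequence
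\[
H_2(V_0)\to H_2(V)\to\Z^k\to0
\]
is exact, where the second map records intersections with the core tori. Thus the $\eps(q_i)$ are a basis of a summand whose orthogonal complement is the image of $H_2(V_0)$. Extend them to a basis of this complement, and lift the new basis elements to classes $p_j$ coming from $H_2(V_0;R)$. These are disjoint from the core tori, so $\{q_i,p_j\}$ is a reduction.
\end{proof}

\begin{theorem}\label{thm:invariance}
The forms of any two reductions of fillings of $M_L$ are equal in $\W_m$.
\end{theorem}

The proof is algebraic, and is given in Section \ref{sec:invariance}.

\begin{definition}\label{def:w}
Let $\beta(L)=m-1$ and $\kappa(L)=0$. The \emph{Witt invariant} $w(L)\in\W_m$ is the class of the form of any reduction of any filling of $M_L$.
\end{definition}

\subsection{Proof of Theorem \ref{thm:main}}
We have not required the filling in Definition \ref{def:w} to be spin. The following proposition shows that nothing is lost.

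\begin{proposition}\label{prop:spin}
If some filling of $M_L$ admits a reduction with $l=0$, then $L$ is $0.5$-solvable.
\end{proposition}
\begin{proof}
Let $V_0$ and $N$ be as in Lemma \ref{lem:surfaces}. By part (3) of that lemma, the intersection form of $V_0$ is zero. Since $H_1(V_0)$ is free, $V_0$ is spin. Cap off each component of $N$ with a simply connected $4$-manifold over which its spin structure extends. Let $X$ be the union of the caps, and let $V'=V_0\cup X$. This is a spin filling of $M_L$.

Since $H_1(N)$ is free, $H_2(X)=H_2(N)\oplus U$, where $H_2(N)$ is the radical and $U$ is even and unimodular. Thus $H_2(V')=U\oplus U^\perp$. Let $Q$ be the image of $H_2(N)$ in $H_2(V')$, which is also the image of $H_2(V_0)$. The exact sequence
\[
H_2(V_0)\to H_2(V')\to H_2(X,N)\cong\operatorname{Hom}(H_2(X),\Z)
\]
shows that $Q=(U+Q)^\perp$. In other words, $Q$ is a Lagrangian summand of $U^\perp$. In particular $V'$ and $U$ have the same signature.

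Every spin structure on $M_L$ extends over $V'$, because $H^1(V';\Z/2)\cong H^1(M_L;\Z/2)$. So the union of $V'$ with the trace of zero surgery on $L$ is a closed spin manifold. The trace has signature zero, and Rokhlin's theorem shows that the signature of $U$ is divisible by $16$. After adding copies of $\pm K3$ to a cap, we may assume that it is zero, so that $U$ has a Lagrangian summand $U_0$.

Now $Q\oplus U_0$ is a Lagrangian summand of $H_2(V')$, and it is the image of the isotropic subgroup $H_2(N)\oplus U_0$ of $H_2(X)$. The caps are disjoint and simply connected. Hence choosing a lift of each cap gives a map $H_2(X)\to H_2(V';R)$ under which $\lambda$ restricts to the integral intersection form. In this way a basis of $Q\oplus U_0$ lifts to a reduction of $V'$ with $l=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $L$ is $0.5$-solvable, then there is a reduction with empty form. So $\beta(L)=m-1$ and $\kappa(L)=0$ by Proposition \ref{prop:existence}, and $w(L)=0$.

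Conversely, suppose that the three conditions hold. By Lemma \ref{lem:link} and Proposition \ref{prop:existence} there is a filling with a reduction, whose form $B$ is trivial in $\W_m$. A connected sum with $\pm\mathbb{CP}^2$ adds a block $\langle\pm1\rangle$ to $B$, so we may assume that $B$ is metabolic. After a change of basis among the $p_j$, the form $\lambda$ vanishes on the span of $p_1,\dots,p_{l/2}$. These classes and the $q_i$ are a reduction with empty form, and Proposition \ref{prop:spin} applies.
\end{proof}

\section{Realizations of the invariants}\label{sec:realization}
We realize $\kappa$ by adapting arguments of Turaev \cite{Turaev} and Levine \cite{Levine89}, and we realize $w$ by a multivariable version of Levine's surgery construction of knots with a given Alexander polynomial \cite{Levine65}.

\begin{proof}[Proof of Theorem \ref{thm:realization}(1)]
By Proposition \ref{prop:H3}, it suffices to realize each $y\in H_3(G_1)$ as $\rho_*[M_L]$ for a metabelian lift $\rho$. Represent $y$ by a closed connected $3$-manifold $N$ over $G_1$. After taking connected sums with $S^1\times S^2$, we may assume that $\pi_1(N)\to G_1$ is onto.

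We first correct the homology. By \eqref{eqn:Gs}, the kernel of $H_1(N)\to H$ is generated by loops which are trivial in $G_1$. Let $X$ be the exterior of a wedge of such loops, so that $H_1(X,\partial X)=H$. Then $H_1(X)\cong H^2(X,\partial X)$ is torsion-free, and the kernel of $H_1(\partial X)\to H_1(X)$ is a Lagrangian summand. Glue a handlebody to $X$ so that its meridians span a complementary Lagrangian. The resulting manifold $N'$ has $H_1(N')=H_1(X,\partial X)=H$. The map $N\to BG_1$ factors up to homotopy through $X/\partial X$. So $N'$ also represents $y$, and $\pi_1(N')\to G_1$ is onto.

Next choose disjoint knots in $N'$ representing $t_1,\dots,t_m$, and let $E$ be their exterior. These knots have dual surfaces, so their meridians are null-homologous in $E$. Filling $E$ along longitudes gives a homology sphere $Y$. The cores form a link $L'\subset Y$ whose meridians represent the $t_i$ and whose zero surgery is $N'$.

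Finally, choose a framed link $J\subset Y-L'$ on which surgery gives $S^3$. The quotient of $G_1$ by the normal closure of the images of the meridians of $L'$ is a quotient of $\pi_1(Y)$. It is both perfect and solvable, and hence trivial. So after band summing $J$ with meridians of $L'$, which is an isotopy of $J$ in $Y$, each component of $J$ is trivial in $G_1$. In particular it has linking number zero with each component of $L'$. Surgery on $J$ now turns $L'$ into a link $L\subset S^3$ with vanishing linking numbers, and its trace is a bordism over $G_1$ from $N'$ to $M_L$. The resulting map $\rho$ is a metabelian lift for $M_L$ with $\rho_*[M_L]=y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}(2)]
Let $B$ be an invertible Hermitian matrix over $R$. After stabilizing, changing basis, and clearing denominators, we may assume that $B$ has entries in $\Lambda$ and that $\eps(B)$ is diagonal. Then $B-\eps(B)$ is a sum of matrices
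\begin{equation}\label{eqn:elementary}
\pm\big((h-1)E_{ij}+(h^{-1}-1)E_{ji}\big),\qquad h\in H,
\end{equation}
where the $E_{ij}$ are matrix units and $i=j$ is allowed.

Start with a dotted $m$-component unlink $U$ and a split unlink $c_1\cup\dots\cup c_n$ with framings given by $\eps(B)$. For each term \eqref{eqn:elementary}, insert two clasps of opposite signs between $c_i$ and $c_j$ along parallel arcs, and then pass one of the arcs through $U$ so that it winds around $h$. The $c_i$ remain null-homotopic in the complement of $U$, and they remain a $\pm1$-framed unlink if $U$ is ignored. Blowing them down turns $U$ into a link $L\subset S^3$, and the diagram describes a filling $V$ of $M_L$.

The cores of the $2$-handles, capped off by the evident null-homotopies, are immersed spheres giving a basis of $H_2(V)$. Each clasp contributes one double point, so each pair of clasps changes their equivariant intersection matrix by \eqref{eqn:elementary}. These spheres are therefore a reduction with $k=0$ and form $B$. By Proposition \ref{prop:existence} we have $\beta(L)=m-1$ and $\kappa(L)=0$, and $w(L)=[B]$.
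\end{proof}

\begin{example}
Let $m=2$ and $B=\langle1+(t_1-2+t_1^{-1})(t_2-2+t_2^{-1})\rangle$. The link constructed above has the Alexander nullity of the unlink, and its components have Alexander polynomial one. Setting $t_1=t_2=-1$ gives a homomorphism $R\to\Q$ which sends the determinant of any trivial element of $\W_2$ to plus or minus a square. It sends $\det B$ to $17$, so this link is not $0.5$-solvable.
\end{example}

\subsection{String links}
Let $E(\sigma)$ be the exterior of a string link $\sigma$, and let $\widehat\sigma$ be its closure. Since $H_2(E(\sigma))=0$, the proof of Lemma \ref{lem:lift} shows that the bottom meridians and the top meridians each give a basis of $\A(E(\sigma))$. The Gassner matrix $\gamma(\sigma)$ is the matrix which compares these bases.

\begin{proof}[Proof of Corollary \ref{cor:string}]
The group of $\widehat\sigma$ is obtained from $\pi_1(E(\sigma))$ by identifying the top and bottom meridians, so its module $\A$ is the cokernel of $\gamma(\sigma)-1$. Hence $\gamma(\sigma)=1$ if and only if $\beta(\widehat\sigma)=m-1$. In particular $\F_{0.5}\subset\ker\gamma$.

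Let $\sigma,\tau\in\ker\gamma$, and identify the boundaries of their exteriors using zero framings. Then $E(\sigma)\cup-E(\tau)$ is the zero surgery on the closure of $\sigma\tau^{-1}$. In particular $M_{\widehat\sigma}$ and $M_{\widehat\tau}$ both contain the handlebody $E(1)$. By Lemma \ref{lem:lift} we may choose metabelian lifts for them which agree on $E(1)$, and so
\[
\kappa(\widehat{\sigma\tau^{-1}})=\kappa(\widehat\sigma)-\kappa(\widehat\tau).
\]
Suppose that both terms on the right vanish, and choose fillings $V_\sigma$ and $V_\tau$ with reductions. Then $V_\sigma\cup_{E(1)}-V_\tau$ is a filling of $E(\sigma)\cup-E(\tau)$ with second homology $H_2(V_\sigma)\oplus H_2(V_\tau)$. The two reductions combine to a reduction of it, so
\[
w(\widehat{\sigma\tau^{-1}})=w(\widehat\sigma)-w(\widehat\tau).
\]
Slice links are $0.5$-solvable, so these formulas show that $\kappa$ and $w$ are concordance invariants and define homomorphisms on $\ker\gamma$ and $\ker\kappa$. Every link is the closure of a string link, so both are onto by Theorem \ref{thm:realization}. By Theorem \ref{thm:main}, $\ker w=\F_{0.5}$.
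\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:braid}]
Let $K$ be the kernel of $\gamma$ on $P_m$. A braid with $0.5$-solvable closure lies in $K$, which proves one direction. Conversely, if no non-trivial braid has $0.5$-solvable closure, then $K$ embeds in $\ker\gamma/\F_{0.5}$, and so $K$ is solvable. The quotient of $P_m$ by its center has a normal series with non-abelian free factors, so it has no non-trivial solvable normal subgroup. Hence $K$ consists of powers of the full twist. By Lemma \ref{lem:link} the elements of $K$ have vanishing linking numbers, so $K$ is trivial.
\end{proof}

\section{Proof of Theorem \ref{thm:invariance}}\label{sec:invariance}
We first recall what we need from \cite{Ranicki80} and \cite[Sections 1 and 3]{Ranicki92}. For a ring with involution $\Gamma$, let $L^n(\Gamma)$ and $L_n(\Gamma)$ be the cobordism groups of $n$-dimensional symmetric and quadratic Poincar\'e complexes. Chain complexes are finite and free, with no restriction on their degrees, so both theories are $4$-periodic. The group $L_4(\Gamma)$ is the Witt group of non-singular quadratic forms on free modules. An invertible Hermitian matrix, placed in degree two, gives a class in $L^4(\Gamma)$. The group $L^4(\Z)$ is generated by $\langle1\rangle$, and $L^4(\Q)$ is the Witt group of $\Q$. A closed $n$-manifold $Z$ over $H$ has a symmetric signature $\sigma^*(Z)\in L^n(\Lambda)$.

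Let $\mathbb T$ be the category of complexes over $\Lambda$ which become contractible over $R$, or equivalently over $\Z$. There are exact localization sequences \cite[3.9 and 3.13]{Ranicki92}, compatible with symmetrization:
\begin{equation}\label{eqn:localization}
L_4(\Lambda)\to L_4(R)\to L_3(\mathbb T),\qquad L^4(\Lambda)\to L^4(R)\to L^3(\mathbb T).
\end{equation}

The first lemma relates a reduction to the symmetric signature. The other two return from symmetric $L$-theory to matrices.

\begin{lemma}\label{lem:signature}
Let $Z$ be a closed connected $4$-manifold with $H_1(Z)=H$, and let $B$ be the form of a reduction of $Z$. Then $B$ represents the image of $\sigma^*(Z)$ in $L^4(R)$.
\end{lemma}
\begin{proof}
Let $(C,\varphi)$ be the symmetric Poincar\'e complex of $Z$ over $R$. The integral homology of $Z$ is free and invertibility over $R$ is detected by $\eps$. So after cancelling contractible summands, we may assume that the differentials of $C$ vanish modulo $I$. The duality map $\varphi_0\colon C^{4-*}\to C$ is then an isomorphism, and $C^2$ has rank $n=2k+l$.

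Represent the Poincar\'e duals of the $q_i$ and $p_j$ by cocycles. These are part of a basis of $C^2$. Let $P$ be their span, and let $Q\subset P$ be the span of those dual to the $q_i$. The summand $\varphi_0(Q)$ of $C_2$ annihilates $P$ and has rank $k$, so it is the whole annihilator of $P$. Since $\varphi_0(\delta C^1)$ consists of boundaries, it also annihilates $P$. Therefore $\delta C^1\subset Q$.

It follows that $D^*=(C^0\to C^1\to P)$ is a subcomplex of $C^*$, and that it maps to $P/Q$ placed in degree two. Let $(C',\varphi')$ be the complex $(P/Q)^*$ in degree two, with the form $B$. Dualizing gives chain maps $f\colon C\to D$ and $g\colon C'\to D$. As $D$ vanishes above degree two, a $4$-dimensional symmetric structure on $D$ is just a Hermitian form on $P$ which vanishes on coboundaries. The structures pushed forward by $f$ and by $g$ are both the restriction of the intersection form. Thus $(f,g)\colon(C\oplus C',\varphi\oplus-\varphi')\to D$ is a symmetric pair.

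This pair is Poincar\'e if the sequence
\[
0\to D^{4-*}\to C\oplus C'\to D\to0
\]
is exact. Outside degree two, this holds because $\varphi_0$ is an isomorphism. In degree two, it says that $P$ is a Lagrangian of $C^2\oplus-(P/Q)$. This holds because $P$ is an isotropic summand of rank $k+l=(n+l)/2$. So the pair is a cobordism from $(C,\varphi)$ to $B$.
\end{proof}

\begin{lemma}\label{lem:quadratic}
If the symmetrization of $x\in L_4(R)$ comes from $L^4(\Lambda)$, then $x$ comes from $L_4(\Z)$.
\end{lemma}
\begin{proof}
We first show that $L_3(\mathbb T)\to L^3(\mathbb T)$ is an isomorphism; for one variable, compare \cite[Section 7.9]{Ranicki81}. Quadratic and symmetric structures on a complex $C$ are related by a long exact sequence whose third term is the Tate hypercohomology of $\Z/2$ with coefficients in $C\otimes_\Lambda C$. Put $\overline C=\Z\otimes_\Lambda C$, and consider the surjection $C\otimes_\Lambda C\to\overline C\otimes\overline C$. Its kernel has a $\Z$-basis consisting of the elements $a\otimes(h-1)b$, where $a$ and $b$ are basis elements of $C$ and $1\neq h\in H$. The involution sends such an element to $\pm b\otimes(h^{-1}-1)a$, and $h\ne h^{-1}$. So the kernel is a bounded complex of free $\Z[\Z/2]$-modules, and its Tate hypercohomology vanishes. If $C\in\mathbb T$ then $\overline C$ is contractible, and the Tate hypercohomology of $C\otimes_\Lambda C$ vanishes as well. Hence quadratic and symmetric structures agree on complexes and pairs in $\mathbb T$, as claimed.

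By \eqref{eqn:localization}, $x$ now comes from $L_4(\Lambda)$. The splitting theorem \cite{Shaneson}, in its formulation by products \cite{Ranicki80}, gives
\[
L_4(\Lambda)=\bigoplus_{J\subset\{1,\dots,m\}}\sigma^*(T^J)\otimes L_{4-|J|}(\Z),
\]
where $T^J$ is the coordinate torus. It remains to show that each summand with $J\ne\emptyset$ maps to zero in $L_4(R)$. Since $L_{\rm odd}(\Z)=0$, we may assume that $|J|$ is even. Choose $j\in J$. An element of the summand is the product of $\sigma^*(T^{J-\{j\}})$ with an element of $L_{\rm odd}(\Z[t_j^{\pm1}])$.

Let $R_j\subset R$ be the localization of $\Z[t_j^{\pm1}]$ at the elements of augmentation one. Then $L_{\rm odd}(R_j)$ is the odd-dimensional homology surgery group of $\Z[t_j^{\pm1}]\to\Z$. For a surjection of rings, the odd-dimensional homology surgery group injects into the $L$-group of the target \cite[Section 2]{CS}. So $L_{\rm odd}(R_j)=0$, and the summand maps to zero by naturality of products.
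\end{proof}

\begin{lemma}\label{lem:odd}
Let $B$ be an invertible Hermitian matrix over $R$ whose class in $L^4(R)$ comes from $L^4(\Lambda)$. Then $B$ is trivial in $\W_m$.
\end{lemma}
\begin{proof}
Adding unimodular integer forms to $B$ changes neither the hypothesis nor the conclusion. So we may assume that $\eps(B)$ is the sum of $\langle1\rangle$ and hyperbolic planes. Let $x$ be the first basis vector. Then $\eps(x)$ is characteristic, and $B(x,x)=1+u+\bar u$ for some $u\in I$. Since $I/I^2$ is free abelian on the $t_i-1$, we can write
\[
u=\sum_{i\in J}(t_i-1)+\sum_ra_rb_r
\]
for a subset $J\subset\{1,\dots,m\}$ and elements $a_r\in I\cup\{2\}$ and $b_r\in I$. For each $r$, add a hyperbolic plane with basis $y_r,z_r$, and put $x'=x+\sum_r(a_ry_r-\overline{b_r}z_r)$. Then $\eps(x')$ is still characteristic, and the square of $x'$ is the unit
\[
\delta_J=1+\sum_{i\in J}(t_i-2+t_i^{-1}).
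\]
So we may assume that $B=\langle\delta_J\rangle\oplus B_0$ with $\eps(B_0)$ even. By \eqref{eqn:even}, $B_0=\psi+\psi^*$ for a matrix $\psi$ over $R$.

Suppose that $i\in J$. Setting $t_i=-1$ and the other variables equal to $1$ gives a homomorphism $e\colon R\to\Z_{(2)}\subset\Q$ which takes $\Lambda$ to $\Z$. By hypothesis, the Witt class of $e(B)$ over $\Q$ is a multiple of $\langle1\rangle$. So $\det e(B)$ is plus or minus a square, and is congruent to $\pm1$ modulo $8$.

On the other hand, the determinant of an even unimodular form over $\Z_{(2)}$ is $\pm1$ or $\pm3$ modulo $8$ according as the Arf invariant of its quadratic form modulo $2$ is $0$ or $1$ \cite{Levine66}. Since $e(\psi)\equiv\eps(\psi)$ modulo $2$ and $\det\eps(B_0)=\pm1$, we get $\det e(B_0)\equiv\pm1$ modulo $8$. As $e(\delta_J)=-3$, this is a contradiction.

Thus $J$ is empty and $B=\langle1\rangle\oplus B_0$. Lemma \ref{lem:quadratic} now applies to $[\psi]\in L_4(R)$. It shows that $B_0$ is congruent to an integer matrix after adding hyperbolic planes, so $B$ is trivial in $\W_m$.
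\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
Let $V$ and $V'$ be fillings of $M_L$ with reductions whose forms are $B$ and $B'$, and let $Z=V\cup-V'$. By the Mayer-Vietoris sequence, $H_1(Z)=H$ and $H_2(Z)=H_2(V)\oplus H_2(V')$. The two reductions therefore combine to a reduction of $Z$ with form $B\oplus-B'$. By Lemma \ref{lem:signature}, the class of this form in $L^4(R)$ comes from $L^4(\Lambda)$. By Lemma \ref{lem:odd}, it is trivial in $\W_m$, and so $[B]=[B']$.
\end{proof}

\end{document}
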